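\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{%
\newenvironment{rep#1}[1]{%
 \def\rep@title{#2 \ref{##1}}%
 \begin{rep@theorem}}%
 {\end{rep@theorem}}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newreptheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sphere}{\widehat{\mathbb{C}}}
\newcommand{\PP}{\mathcal{P}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Networks of curves, Hankel matrices and the corona theorem}
\author{Claude}
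\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the corona theorem for every plane domain whose boundary is contained in a finite union of $C^1$ arcs. The arcs may cross and touch in any way, no thickness is required of the boundary, and the bounds on the solutions do not depend on the connectivity. The proof uses rational maps of bounded degree to show that certain Hankel matrices have bounded rank, up to errors which are summable over all locations and scales.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open subset of the Riemann sphere and let $H^\infty(\Omega)$ be the algebra of bounded holomorphic functions on $\Omega$. Given $\delta>0$, we call $f_1,\dots,f_n\in H^\infty(\Omega)$ \textit{corona data} if
\begin{equation}\label{data}
\delta\leq \max_j |f_j(z)|\leq 1 \qquad (z\in\Omega).
\end{equation}
The \textit{corona theorem} holds in $\Omega$ if for all corona data there are $g_1,\dots,g_n\in H^\infty(\Omega)$ with $\sum_j f_jg_j=1$. Equivalently, $\Omega$ is dense in the maximal ideal space of $H^\infty(\Omega)$.\\

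On a domain with finitely many boundary curves, bounded holomorphic functions are well understood. Fortier Bourque and Younsi \cite{FBY} describe the Ahlfors functions of all such domains by rational maps whose degree is the connectivity, and the corona theorem holds in them by the work of Carleson \cite{CAR} and Alling \cite{ALL}. The difficulty is to find estimates which do not deteriorate as the connectivity grows. The subadditivity of analytic capacity, recently proved by Sarkar \cite{SAR}, is one such estimate. The corona problem for plane domains asks for another, as Gamelin showed \cite{GAM}. The aim of this paper is to obtain it when the boundary lies in a finite union of arcs.\\

A \textit{regulated arc} is the image of a map
$$
\gamma(s)=\gamma(0)+\int_0^s e^{i\theta(u)}\,du, \qquad 0\leq s\leq L,
$$
where the real function $\theta$ has one-sided limits at every point. Examples are $C^1$ arcs and boundaries of bounded convex sets. A \textit{network} is a finite union of regulated arcs, with no condition on how they meet. Our main theorem is the following:

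\begin{reptheorem}{MainTheorem}
Let $\Gamma$ be a network, let $n\geq1$ and let $\delta>0$. There is a constant $C=C(\Gamma,n,\delta)$ with the following property. If $\Omega\subset\Sphere$ is an open set with $\partial\Omega\subset\Gamma$ and $f_1,\dots,f_n\in H^\infty(\Omega)$ satisfy \eqref{data}, then there are $g_1,\dots,g_n\in H^\infty(\Omega)$ such that $\sum_j f_jg_j=1$ and $\|g_j\|_\infty\leq C$ for each $j$.
\end{reptheorem}

Carleson \cite{CAR2} treated complements of homogeneous subsets of a line, and Garnett and Jones \cite{GJ} treated complements of all closed subsets of a line. Moore \cite{MOO} replaced the line by a $C^{1+\alpha}$ curve. Enr\'iquez-Salamanca and Gonz\'alez gave another proof of his theorem and extended it to certain smooth quasicircles \cite{EG,EG2}. NewDelman \cite{NEW} treated homogeneous subsets of a Lipschitz graph, a case first proved in unpublished work of Jones. Other classes of infinitely connected domains appear in \cite{BEH,JM,HAN}.\\

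The results on curves just quoted concern a single simple curve, and those which need no thickness assumption rest on the reflection symmetry used in \cite{GJ}. Theorem \ref{MainTheorem} uses neither symmetry nor thickness. It contains the theorems of Garnett--Jones and Moore, and removes the H\"older condition from the latter. It also applies to curves which branch or touch. For instance, the corona theorem holds in the complement of any closed subset of two segments crossing at an arbitrary angle, of a compact real algebraic curve, or of finitely many $C^1$ curves tangent to one another along Cantor sets. In the last example $\Omega$ may contain infinitely many channels, each arbitrarily narrow compared to its length.\\

The main tool is an inequality for a single bounded function $f$. In its statement, $\sigma$ is a density on the boundary which annihilates $H^\infty(\Omega)$ and $h$ is its Cauchy transform; see section 4. Roughly speaking, it says that on each square $f$ stays close to a set of at most $d_0$ values, up to errors whose sum, weighted by $|h|$, is finite.

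\begin{reptheorem}{FiniteRank}
There are constants $d_0$ and $C$, depending only on $\Gamma$, with the following property. Let $\sigma$ be an annihilator with Cauchy transform $h$, and let $f\in H^\infty(\Omega)$ satisfy $|f|\leq1$. Then one can assign to each dyadic square $Q$ a monic polynomial $\Pi_Q$ of degree $d_0$, with all its roots in $\overline\DD$, so that
$$
\sum_Q \frac1{\ell(Q)}\int_{3Q}|h|\,|\Pi_Q(f)|\,dA\leq C\|\sigma\|_1 .
$$
\end{reptheorem}

To prove this, we average the Hankel matrix $(f^{i+j}\sigma)$ at all scales. Any norm of these averages, integrated over the plane, increases as the scale decreases and remains bounded. Where the increase is small, the averages are nearly positive in a suitable pair of bases. We then integrate against a rational map with positive real part on $\Gamma$. The resulting matrix has bounded rank, and positivity transfers this bound to the averages themselves.\\

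Several ingredients are classical. We use duality and the Koszul identity as in the proofs of H\"ormander and Wolff (see \cite[Chapter VIII]{GAR}), the easy half of Kronecker's theorem on Hankel matrices of finite rank, the Hartogs--Rosenthal method of rational approximation, and averaging over translated grids as in \cite{NTV}. Theorem \ref{MainTheorem} does not decide the corona problem for arbitrary plane domains, and it does not cover general Lipschitz graphs.\\

Section 2 describes how a network looks from a point outside it, and section 3 constructs the rational maps. In section 4, we pass to the dual problem. Section 5 collects facts about polynomials and singular values, and section 6 contains the proof of Theorem \ref{FiniteRank}. In section 7, we set up a stopping-time argument which is used in section 8 to prove Theorem \ref{MainTheorem}.

\section{Networks}

Throughout, $\Gamma$ is a network. Adding finitely many segments, we may and do assume that it is connected. The letters $c$ and $C$ denote positive constants which may change from line to line. Until section 7 they depend only on $\Gamma$, unless otherwise stated. Squares have sides parallel to the axes, $\ell(Q)$ is the side length of $Q$, and $3Q$ is the concentric square three times as large.

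\begin{lemma}\label{geometry}
There are constants $c_0>0$, $J_0$ and $p_0$, depending only on $\Gamma$, such that:
\begin{enumerate}[(i)]
\item every square $S$ contains a point at distance at least $c_0\ell(S)$ from $\Gamma$;
\item for every $z_0\in\CC\setminus\Gamma$ there are an even integer $p\in[4,p_0]$ and at most $J_0$ annuli of the form $\{2^j\leq|\zeta-z_0|\leq2^{j+1}\}$, $j\in\ZZ$, such that
$$
\Re\,(\zeta-z_0)^p\geq\tfrac12|\zeta-z_0|^p
$$
for every $\zeta\in\Gamma$ outside these annuli.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<\varepsilon\leq1/2$, call a subarc \textit{$\varepsilon$-flat with direction $\theta_0$} if $|\theta-\theta_0|\leq\varepsilon$ almost everywhere on its parameter interval. For $s<s'$ in that interval, the chord $\gamma(s')-\gamma(s)$ then has argument within $\varepsilon$ of $\theta_0$ and length at least $(s'-s)/2$. A function with one-sided limits is a uniform limit of step functions. Hence $\Gamma$ is a finite union of $\frac12$-flat arcs $\Gamma_1,\dots,\Gamma_N$. It follows that for $0<\eta<1$, the points of $S$ within distance $\eta\ell(S)$ of $\Gamma$ have area at most $CN\eta\ell(S)^2$. This proves (i).\\

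By Dirichlet's pigeonhole argument there is $p_0=p_0(N)$ such that, given any $2N$ angles, some even integer $p\in[4,p_0]$ multiplies all of them to within $\pi/12$ of $2\pi\ZZ$. Put $\varepsilon:=\pi/(8p_0)$. Each point of the parameter interval of $\Gamma_a$ has a neighborhood whose left and right parts are $\varepsilon$-flat. By compactness there is $r_0>0$ such that, for every $z_0$, the set $\Gamma\cap\{|\zeta-z_0|<r_0\}$ is covered by at most $2N$ subarcs of $\Gamma$ which are $\varepsilon$-flat. Choose $p$ for their directions.\\

Let $\Gamma'$ be one of these subarcs, with direction $\theta'$. Let $\zeta'$ be its nearest point to $z_0$ and put $d':=|\zeta'-z_0|>0$. If $\zeta\in\Gamma'$ and $|\zeta-z_0|\geq2d'/\varepsilon$, then the angle between $\zeta-z_0$ and $\zeta-\zeta'$ is at most $\varepsilon$. So the argument of $\zeta-z_0$ is within $2\varepsilon$ of $\theta'$ modulo $\pi$, and
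$$
|\arg(\zeta-z_0)^p|\leq\pi/12+2\varepsilon p_0=\pi/3 .
$$
For the remaining points of $\Gamma$, the distance to $z_0$ lies in one of the intervals $[d',2d'/\varepsilon]$ or in a single interval $[\rho,\rho+\operatorname{diam}\Gamma]$ with $\rho\geq r_0$. Each of these meets a bounded number of the intervals $[2^j,2^{j+1}]$.
\end{proof}

In particular, $\Gamma$ has zero area. Lemma \ref{geometry} and connectedness are the only properties of $\Gamma$ used below.

\section{Rational maps}

By Lemma \ref{geometry}, the function $(\zeta-z_0)^{-p}$ has positive real part on $\Gamma$ except at boundedly many scales. We correct it at those scales by adding boundedly many poles.

\begin{lemma}\label{kernel}
There is an integer $m$, depending only on $\Gamma$, with the following property. Let $z_0\in\CC\setminus\Gamma$ and let $p$ be as in Lemma \ref{geometry}. Then there is a rational map $g$ of degree at most $m$, with $g(\infty)=1$ and no poles on $\Gamma$, such that the function
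$$
b(\zeta):=g(\zeta)\,\frac{|\zeta-z_0|^p}{(\zeta-z_0)^p}
$$
satisfies, for all $\zeta,\zeta'\in\Gamma$,
$$
\Re b(\zeta)\geq\tfrac14,\qquad |b(\zeta)|\leq2,\qquad |b(\zeta)-b(\zeta')|\leq C\,\frac{|\zeta-\zeta'|}{\dist(z_0,\Gamma)} .
$$
\end{lemma}

\begin{proof}
Translate so that $z_0=0$ and put $\omega(\zeta):=\zeta/|\zeta|$. We may assume that each annulus in Lemma \ref{geometry} meets $\Gamma$. Let $\chi$ be a smooth function with $0\leq\chi\leq1$ and $|\nabla\chi|\leq C/|\zeta|$, equal to $1$ on these annuli and supported in their union with the adjacent dyadic annuli. Put $G:=\chi\,(\omega^p-1)$. The function
$$
(1+G)\,\overline\omega^{\,p}=\chi+(1-\chi)\,\overline\omega^{\,p}
$$
has modulus at most $1$ and has real part at least $1/2$ on $\Gamma$. Moreover,
$$
G(\zeta)=\frac1\pi\int\frac{\overline\partial G(w)}{\zeta-w}\,dA(w),\qquad |\overline\partial G(w)|\leq\frac C{|w|},
$$
and the integral extends over at most $3J_0$ annuli $\{\rho\leq|w|\leq2\rho\}$, each with $\rho\geq\dist(0,\Gamma)/4$.\\

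Fix a small $\eta>0$ and cut each such annulus by a square grid of mesh $\eta\rho$. In every square $S$ of the grid choose a point $w_S$ at distance at least $c_0\eta\rho$ from $\Gamma$. On the part of the annulus inside $S$, replace $1/(\zeta-w)$ by $1/(\zeta-w_S)$. This turns $1+G$ into a rational map $g$ of degree at most $CJ_0/\eta^2$.\\

Let $\zeta\in\Gamma$. For each annulus, the squares within distance $3\eta\rho$ of $\zeta$ contribute at most $C\eta$ to $|g(\zeta)-1-G(\zeta)|$. On the other squares the kernel changes by at most $C\eta\rho/|\zeta-w|^2$, so they contribute at most $C\eta\log(1/\eta)$. We can therefore fix $\eta$, depending only on $\Gamma$, so that $|g-1-G|\leq1/4$ on $\Gamma$. This gives the first two inequalities. Each partial fraction of $g$ has residue at most $C\eta^2\rho$ in modulus and pole at distance at least $c_0\eta\rho$ from $\Gamma$, so its Lipschitz constant on $\Gamma$ is at most $C/\rho$. Since $\omega$ has Lipschitz constant at most $2/\dist(0,\Gamma)$ on $\Gamma$, the third inequality follows.
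\end{proof}

\section{Annihilators}

Let $\Omega$ be an open set with $\partial\Omega\subset\Gamma$. It is a union of components of $\Sphere\setminus\partial\Omega$, and corona data extend to the other components by $(1,0,\dots,0)$. From now on we therefore assume that $\Omega\supset\Sphere\setminus\Gamma$.\\

Every component of $\Sphere\setminus\Gamma$ is simply connected. Choose a conformal map from $\DD$ onto each of them. Let $X$ be the disjoint union of the corresponding unit circles, with Lebesgue measure. The radial limits of the conformal maps define, almost everywhere, a function $\zeta:X\to\Gamma$. In the same way, every $u\in H^\infty(\Omega)$ has a boundary function in $L^\infty(X)$, also denoted by $u$. For $S\subset\CC$ we write $X_S:=\zeta^{-1}(S)$.

\begin{lemma}\label{boundary}
Taking boundary functions identifies $H^\infty(\Omega)$ isometrically with a weak-$*$ closed subalgebra of $L^\infty(X)$. Moreover, given $f_1,\dots,f_n\in H^\infty(\Omega)$, $\mu\in L^1(X)$ and $\eta>0$, there are compact sets $K_1,K_2\subset X$ with
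$$
\int_{X\setminus(K_1\cup K_2)}|\mu|<\eta ,
$$
on each of which $\zeta$ is injective and $\zeta,f_1,\dots,f_n$ are continuous.
\end{lemma}

\begin{proof}
The map is isometric since $\Omega\setminus\Gamma$ is dense in $\Omega$. A bounded sequence in $H^\infty(\Omega)$ has a locally uniformly convergent subsequence, and the boundary functions then converge weak-$*$. Thus the unit ball is weak-$*$ compact, and the subalgebra is closed by the Krein--\v Smulian theorem.\\

Suppose that three points of $X$ have the same image under $\zeta$. The images of the outer halves of the corresponding radii, together with their common endpoint, form a triod. Different endpoints give disjoint triods, and a family of disjoint triods in the sphere is countable \cite{TRI}. Each fiber of $\zeta$ has measure zero by the uniqueness theorem of F. and M. Riesz. Hence $\zeta$ is at most two-to-one outside a null set. By Lusin's theorem there is a compact set $K$, carrying all but $\eta/2$ of the mass of $|\mu|$, on which $\zeta$ is at most two-to-one and all the functions are continuous. Order $X$ by identifying it with a union of intervals. The points of $K$ which come first in their fiber form a Borel set. The map $\zeta$ is injective on this set and on its complement in $K$. Take for $K_1$ and $K_2$ large compact subsets of these two sets.
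\end{proof}

\begin{definition}
A function $\sigma\in L^1(X)$ is an \textit{annihilator} if $\int_X u\sigma=0$ for every $u\in H^\infty(\Omega)$. Its \textit{Cauchy transform} is
$$
h(z):=\frac1{2\pi i}\int_X\frac{\sigma}{z-\zeta}\qquad(z\in\CC\setminus\Gamma).
$$
\end{definition}

If $u\in H^\infty(\Omega)$ and $z\in\CC\setminus\Gamma$, then the function $\xi\mapsto(u(\xi)-u(z))/(\xi-z)$ also belongs to $H^\infty(\Omega)$. Consequently,
\begin{equation}\label{product}
h(z)u(z)=\frac1{2\pi i}\int_X\frac{u\sigma}{z-\zeta} .
\end{equation}
Almost every translate $Q$ of a given square has the properties that $\partial Q\cap\Gamma$ has zero length and $\int_{\partial Q}\int_X|\sigma|\,|z-\zeta|^{-1}|dz|<\infty$. For such a square, \eqref{product} and Fubini's theorem give
\begin{equation}\label{flux}
\int_{\partial Q}hu\,dz=\int_{X_Q}u\sigma\qquad(u\in H^\infty(\Omega)).
\end{equation}

\begin{lemma}\label{duality}
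Suppose that the equation $\sum_jf_jg_j=1$ has no solution with $\|g_j\|_\infty\leq K$ for all $j$. Then there are $\mu,e_1,\dots,e_n\in L^1(X)$ such that $\int_X\mu=1$ and, for each $j$, $\|e_j\|_1<1/K$ and $f_j\mu-e_j$ is an annihilator.
\end{lemma}

\begin{proof}
The sums $\sum_jf_jg_j$ with $\|g_j\|_\infty\leq K$ form a convex, balanced, weak-$*$ compact set which does not contain $1$. Separate it from $1$ by some $\mu\in L^1(X)$, normalized so that $\int_X\mu=1$. Each functional $g\mapsto\int_Xgf_j\mu$ then has norm less than $1/K$ on $H^\infty(\Omega)$. As $H^\infty(\Omega)$ is weak-$*$ closed, this norm is the distance from $f_j\mu$ to the space of annihilators.
\end{proof}

\section{Polynomials and singular values}

Let $\PP_D$ be the space of polynomials of degree at most $D$, with the $\ell^2$ norm $\|\cdot\|$ on the coefficients.

\begin{lemma}\label{monic}
For every non-zero $P\in\PP_D$ there is a monic polynomial $P^*$ of degree $D$, with all its roots in $\overline\DD$, such that $\|P\|\,|P^*|\leq8^D|P|$ on $\overline\DD$.
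\end{lemma}

\begin{proof}
Write $P=a\prod(w-a_i)$ and put $m_i:=\max(1,|a_i|)$. Then $\|P\|\leq2^D|a|\prod m_i$, and $m_i|w-a_i/m_i|\leq4|w-a_i|$ for $|w|\leq1$. Take $P^*:=w^{D-\deg P}\prod(w-a_i/m_i)$.
\end{proof}

\begin{lemma}\label{hermite}
Let $\Pi$ be monic of degree $D$ with all its roots in $\overline\DD$. Let $\beta:\CC\to\CC$ be bounded by $1$ and holomorphic in the disks of radius $\rho$ about these roots. Then there is $q\in\PP_{D-1}$ with $\|q\|\leq C$ and $|\beta-q|\leq C|\Pi|$ on $\overline\DD$, where $C$ depends only on $D$ and $\rho$.
\end{lemma}

\begin{proof}
Let $O$ be the union of the disks of radius $\rho/2$ about the roots, and let
$$
q(w):=\frac1{2\pi i}\int_{\partial O}\frac{\beta(\xi)}{\Pi(\xi)}\,\frac{\Pi(\xi)-\Pi(w)}{\xi-w}\,d\xi
$$
be the Hermite interpolant. It has bounded norm since $|\Pi|\geq(\rho/2)^D$ on $\partial O$. Within distance $\rho/4$ of a root, Cauchy's formula gives
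$$
\beta(w)-q(w)=\frac{\Pi(w)}{2\pi i}\int_{\partial O}\frac{\beta(\xi)\,d\xi}{\Pi(\xi)(\xi-w)} .
$$
Elsewhere we have $|\Pi(w)|\geq(\rho/4)^D$.
\end{proof}

For a linear map $A$ between finite-dimensional Hilbert spaces, let $s_1(A)\geq s_2(A)\geq\cdots$ be its singular values. The sum $N_j(A):=s_1(A)+\dots+s_j(A)$ is a norm, the \textit{Ky Fan norm}, and we write $\|A\|_*$ for the sum of all the singular values. We use two standard facts \cite{BHA}. Composing with contractions does not increase singular values. If $A'$ and $A''$ are complementary diagonal blocks of a square matrix $A$, then $\|A'\|_*+\|A''\|_*\leq\|A\|_*$.

\begin{lemma}\label{polar}
Let $B$ be a square matrix, let $\xi$ be a unit vector, and put
$$
a:=\xi^*(B^*B)^{1/2}\xi\geq0,\qquad \epsilon:=\|B\|_*-\Re\tr B\geq0 .
$$
Then $|\xi^*B\xi-a|\leq\eta a+\epsilon/(2\eta)$ for every $\eta>0$.
\end{lemma}

\begin{proof}
Write $B=WS$ with $W$ unitary and $S=(B^*B)^{1/2}$. The squared Hilbert--Schmidt norm of $(W-I)S^{1/2}$ is $2\epsilon$. Hence $|(B-S)\xi|\leq(2\epsilon)^{1/2}|S^{1/2}\xi|=(2\epsilon a)^{1/2}$.
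\end{proof}

\begin{lemma}\label{kyfan}
Let $A$ and $B$ be linear maps between the same spaces, both of dimension greater than $j$. Let $E_A$ and $E_B$ be the orthogonal projections onto the spans of their first $j$ right singular vectors. There is a real-linear functional $\Lambda$, depending only on $A$, such that $\Lambda(A)=N_j(A)$ and
$$
N_j(B)-\Lambda(B)\geq\tfrac12\bigl(s_j(B)-s_{j+1}(B)\bigr)\|E_BP\|^2
$$
for every unit vector $P$ with $E_AP=0$.
\end{lemma}

\begin{proof}
Let $V$ be the partial isometry of rank $j$ which sends the first $j$ right singular vectors of $A$ to the corresponding left ones. Put $\Lambda(B):=\Re\tr V^*B$. If $s_k,u_k,v_k$ are the singular values and the right and left singular vectors of $B$, then
$$
\Lambda(B)\leq\sum_ks_k|\langle v_k,Vu_k\rangle|\leq\frac12\sum_ks_k(x_k+y_k),
$$
where $x_k:=\|E_Au_k\|^2$ and $y_k:=\|V^*v_k\|^2$. Both sequences take values in $[0,1]$ and have sum at most $j$. Hence $\sum s_ky_k\leq N_j(B)$ and
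$$
\sum_ks_kx_k\leq N_j(B)-(s_j-s_{j+1})\sum_{k\leq j}(1-x_k).
$$
Finally, $1-x_k\geq|\langle u_k,P\rangle|^2$ because $E_AP=0$.
\end{proof}

\section{Hankel matrices}

We need averaging kernels which decay at the same rate as the rational maps of section 3. For an even integer $p\in[4,p_0]$, let $\psi(y):=c_p(1+|y|)^{-p}$, normalized to have integral $1$ over $\CC$, and let $\psi_t(y):=t^{-2}\psi(y/t)$.

\begin{lemma}\label{smoothing}
Let $\varphi$ be a function on $\CC$ with values in a Banach space, such that $\|\varphi\|\leq\psi$ and $\|\varphi(y)-\varphi(y')\|\leq|y-y'|^{1/2}\psi(y)$ whenever $|y-y'|\leq1$. Then
$$
\|\varphi-\psi_s*\varphi\|\leq Cs^{1/2}\psi\qquad(0<s\leq1).
$$
Moreover, $c\psi\leq\psi_1*\psi_{1/2}*\dots*\psi_{2^{1-j}}\leq C\psi$ for all $j\geq1$.
\end{lemma}

\begin{proof}
Split the integral $\int\psi_s(v)(\varphi(y)-\varphi(y-v))\,dA(v)$ at $|v|=1$. The inner part is at most $\psi(y)\int|v|^{1/2}\psi_s(v)\,dA\leq Cs^{1/2}\psi(y)$. For the outer part, use that $\psi_s(v)\leq Cs^2\psi(v)$ when $|v|>1$ and that $\psi*\psi\leq C\psi$.\\

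Applied to a multiple of $\psi$, this gives $\psi_s*\psi\leq(1+Cs^{1/2})\psi$, and the upper bound follows by iteration. For the lower bound, note that the product is the convolution of $\psi$ with a probability measure of bounded first moment. At least half the mass of such a measure lies in a fixed disk.
\end{proof}

Let $\Phi_t$ be the infinite convolution $\psi_t*\psi_{t/2}*\psi_{t/4}*\cdots$, which converges because the first moments are summable. It is an even probability density, it satisfies $\Phi_t=\psi_t*\Phi_{t/2}$, and it tends weakly to the point mass at $0$ as $t\to0$.

\begin{theorem}\label{FiniteRank}
There are constants $d_0$ and $C$, depending only on $\Gamma$, with the following property. Let $\sigma$ be an annihilator with Cauchy transform $h$, and let $f\in H^\infty(\Omega)$ satisfy $|f|\leq1$. Then one can assign to each dyadic square $Q$ a monic polynomial $\Pi_Q$ of degree $d_0$, with all its roots in $\overline\DD$, so that
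$$
\sum_Q \frac1{\ell(Q)}\int_{3Q}|h|\,|\Pi_Q(f)|\,dA\leq C\|\sigma\|_1 .
$$
\end{theorem}

\begin{proof}
Put $r:=m+p_0+1$ and $d:=r+p_0$, with $m$ as in Lemma \ref{kernel}. Define a measure $H$ on $\Gamma$, with values in the $d\times d$ matrices, by
$$
H(S):=\Bigl(\int_{X_S}f^{i+j}\sigma\Bigr)_{0\leq i,j<d}.
$$
We also view $H(S)$ as the bilinear form $(P_1,P_2)\mapsto\int_{X_S}P_1(f)P_2(f)\sigma$ on $\PP_{d-1}$. Let $H_t:=\Phi_t*H$ and $N:=N_r+N_d$.\\

\textit{Step 1: the increase of the norm is summable.} For $t\in2^\ZZ$ and $j\geq1$, write $t_j:=2^{-j}t$ and put
$$
\Delta_j(\cdot,t):=\psi_t*\psi_{t_1}*\dots*\psi_{t_{j-1}}*N(H_{t_j})-N(H_t).
$$
By convexity, the contributions of $N_r$ and of $N_d$ to $\Delta_j$ are both non-negative. The numbers $\nu(t):=\int N(H_t)\,dA$ are at most $C\|\sigma\|_1$, and $\int\Delta_j(\cdot,t)\,dA=\nu(t_j)-\nu(t)$. Summing over $t\in2^\ZZ$ therefore gives at most $Cj\|\sigma\|_1$. Let $\Delta$ be the sum of $2^{-j/2}\Delta_j$ over all $j\geq1$ and all even $p\in[4,p_0]$. In each dyadic square $Q$ choose a point $z_Q$ where $\Delta(\cdot,\ell(Q))$ is at most its mean over $Q$. Then
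\begin{equation}\label{gain}
\sum_Q\ell(Q)^2\Delta(z_Q,\ell(Q))\leq C\|\sigma\|_1 .
\end{equation}

Now fix $Q$ and let $t:=\ell(Q)$. Choose $z_0\in Q$ with $\dist(z_0,\Gamma)\geq c_0t$, and use from now on the exponent $p$ given for $z_0$ by Lemma \ref{geometry}. We abbreviate $\Delta_j(z_Q,t)$ and $\Delta(z_Q,t)$ to $\Delta_j$ and $\Delta$. Put
$$
\Psi(y):=\psi_t(y-z_Q),\qquad \pi_j(y):=(\psi_t*\dots*\psi_{t_{j-1}})(y-z_Q).
$$
The probability densities $\pi_j$ are uniformly comparable to $\Psi$, and $H_t(z_Q)=\int H_{t_j}\pi_j\,dA$.\\

Call a function $\varphi$ \textit{admissible} if $\|\varphi\|\leq C\Psi$ and $\|\varphi(y)-\varphi(y')\|\leq C(|y-y'|/t)^{1/2}\Psi(y)$ for $|y-y'|\leq t$. In that case $\int\varphi H_{t_j}\,dA\to\int\varphi\,dH$ as $j\to\infty$. Telescoping and using Lemma \ref{smoothing}, we get for every $J\geq1$
\begin{equation}\label{expand}
\int\varphi\,dH=\int\varphi H_{t_J}\,dA+\sum_{j>J}\int\varphi_jH_{t_j}\,dA,\qquad\|\varphi_j\|\leq C2^{-j/2}\Psi,
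\end{equation}
where $\varphi_j:=\varphi-\psi_{t_{j-1}}*\varphi$.\\

\textit{Step 2: the matrix $H_t(z_Q)$ almost has rank less than $r$.} Let $s_1\geq\dots\geq s_d$ be its singular values. We claim that
\begin{equation}\label{rank}
s_r\leq C\Delta .
\end{equation}
Take $g$ and $b$ from Lemma \ref{kernel}, and put $k(\zeta):=t^{p-2}g(\zeta)(\zeta-z_0)^{-p}$. This rational map vanishes at infinity. It has fewer than $r$ poles $z_i$, counted with multiplicity, and none is on $\Gamma$. If $P_1$ is divisible by $\prod(w-f(z_i))$, then $kP_1(f)P_2(f)\in H^\infty(\Omega)$ for every $P_2$, so its integral against $\sigma$ vanishes. Hence $\int k\,dH$ has rank less than $r$.\\

Extend $b$ from $\Gamma$ to a function on $\CC$ with Lipschitz constant $C/t$. Composing with the nearest-point projection, we may assume that its values lie in the convex set $\{\Re w\geq1/4,\ |w|\leq2\}$. Then
$$
\varphi(y):=t^{p-2}\,b(y)\max(|y-z_0|,c_0t)^{-p}
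$$
is admissible and equals $k$ on $\Gamma$. There are constants $c_1\leq C_1$ such that $\Re\varphi\geq c_1\pi_j$ and $|\varphi|\leq C_1\pi_j$ for all $j$.\\

Choose isometries $U,V:\CC^r\to\CC^d$ with $U^*H_t(z_Q)V=\operatorname{diag}(s_1,\dots,s_r)$. There is a unit vector $\xi$ in the kernel of $U^*(\int\varphi\,dH)V$. Put $B_j(y):=U^*H_{t_j}(y)V$ and $\beta_j:=\xi^*B_j\xi$, and let $a_j$ and $\epsilon_j$ be the quantities attached to $B_j$ and $\xi$ in Lemma \ref{polar}. Since $\|B_j\|_*\leq N_r(H_{t_j})$, we have
$$
\int\epsilon_j\pi_j\,dA\leq\Delta_j,\qquad\int\beta_j\pi_j\,dA=s:=\sum_{i\leq r}s_i|\xi_i|^2\geq s_r .
$$
Lemma \ref{polar} with $\eta=1/2$ gives
$$
\tfrac23(s-\Delta_j)\leq\int a_j\pi_j\,dA\leq2(s+\Delta_j),\qquad\int|\beta_j|\pi_j\,dA\leq3s+4\Delta_j .
$$
The same lemma with $\eta=c_1/(2C_1)$ gives
$$
\Re\int\varphi\beta_J\,dA\geq\frac{c_1}2\int a_J\pi_J\,dA-C\Delta_J\geq\frac{c_1}3s-C\Delta_J .
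$$
On the other hand, by \eqref{expand} and the choice of $\xi$,
$$
\Bigl|\int\varphi\beta_J\,dA\Bigr|\leq\sum_{j>J}\int|\varphi_j||\beta_j|\,dA\leq C2^{-J/2}s+C\Delta .
$$
Fix $J$ so large that $C2^{-J/2}\leq c_1/6$. As $\Delta_J\leq2^{J/2}\Delta$, we obtain \eqref{rank}.\\

\textit{Step 3: the polynomial.} Write all matrices in the left and right singular bases of $H_t(z_Q)$, and cut them into blocks after the first $r-1$ rows and columns. If $A_j'$ and $A_j''$ are the upper and lower diagonal blocks of $H_{t_j}$, then $\|A_j''\|_*\leq N_d(H_{t_j})-\Re\tr A_j'$. Integrating and using \eqref{rank}, we get
$$
\int\|A_j''\|_*\,\pi_j\,dA\leq\Delta_j+s_r+\dots+s_d\leq\Delta_j+C\Delta .
$$
Thus there are two subspaces of $\PP_{d-1}$, each of codimension $r-1$, such that
\begin{equation}\label{lower}
\int|H_{t_j}(P_1,P_2)|\,\Psi\,dA\leq C(\Delta_j+\Delta)\qquad(j\geq1)
\end{equation}
for all unit vectors $P_1$ in the first subspace and $P_2$ in the second. Since $(r-1)+(p-1)<d$, we can choose $P_2$ divisible by $(w-f(z_0))^{p-1}$. Let $P:=P_1P_2$, and note that $\|P\|\geq c$.\\

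The function $\xi\mapsto P(f(\xi))/(\xi-z_0)^{p-1}$ belongs to $H^\infty(\Omega)$. By \eqref{product},
$$
h(z)P(f(z))=\frac1{2\pi i}\int_X\frac{(z-z_0)^{p-1}\kappa(\zeta)}{z-\zeta}\,P(f)\sigma,\qquad
\kappa(y):=\frac{(\overline{y-z_0})^{p-1}}{\max(|y-z_0|,c_0t)^{2p-2}} ,
$$
because $\kappa(y)=(y-z_0)^{1-p}$ on $\Gamma$. Let $\widetilde\varphi(y)$ be the function $z\mapsto t^{-3}(z-z_0)^{p-1}\kappa(y)/(z-y)$, viewed as an element of $L^1(3Q)$. With $R:=t+|y-z_0|$ and $0<|y-y'|\leq t$, we have
$$
\int_{3Q}\frac{dA(z)}{|z-y|}\leq\frac{Ct^2}R,\qquad
\int_{3Q}\Bigl|\frac1{z-y}-\frac1{z-y'}\Bigr|\,dA(z)\leq\frac{Ct^2}{R^2}\,|y-y'|\log\frac{2t}{|y-y'|} .
$$
Also $|\kappa|\leq CR^{1-p}$ and $|\nabla\kappa|\leq CR^{-p}$. Hence $\widetilde\varphi$ is admissible. Applying \eqref{expand} with $J=1$ to the scalar measure $H(P_1,P_2)$, and then \eqref{lower}, we find
$$
t^{-3}\int_{3Q}|h|\,|P(f)|\,dA\leq C\sum_{j\geq1}2^{-j/2}(\Delta_j+\Delta)\leq C\Delta .
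$$
Let $d_0:=2d-2$ and let $\Pi_Q:=P^*$ be given by Lemma \ref{monic}. The theorem now follows from \eqref{gain}.
\end{proof}

\section{Walls}

In the next section we decide, on each square $Q$, whether to divide by $f_k$ by comparing $|f_k|$ to a radius which we call a \textit{wall}. The wall has to stay away from the values taken by $f_k$, so it must move as $Q$ shrinks. The lemma below shows how to move it at a bounded total cost.\\

Fix a square $Q_0$ and consider its dyadic subsquares down to some fixed generation. Those of the last generation are called \textit{final}, and $\widehat Q$ denotes the parent of $Q$. A family of linear maps $H_Q$ from $\PP_D$ to a finite-dimensional Hilbert space is \textit{additive} if $H_Q$ is the sum of the maps attached to the four children of $Q$, whenever $Q$ is not final.

\begin{lemma}\label{walls}
Let $W_0\subset[0,1]$ be an interval. There are constants $\lambda,c,C>0$, depending only on $D$ and the length of $W_0$, with the following property. For every additive family, there are intervals $I_Q\subset W_0$ of length $\lambda$ and, for $Q\neq Q_0$, polynomials $P_Q\in\PP_D$ such that:
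\begin{enumerate}[(i)]
\item $\|P_Q\|\leq1$, and $|P_Q(w)|\geq c$ whenever $|w|$ is in the convex hull of $I_Q\cup I_{\widehat Q}$;
\item $\displaystyle\sum_{Q\neq Q_0}\|H_QP_Q\|\leq C\sum_{Q\ \mathrm{final}}\|H_Q\|+C\sum_Qs_{D+1}(H_Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarging the target space, we may assume that its dimension exceeds $D$. Put $\lambda_j:=|W_0|(3D+3)^{-j}$. If an interval is cut into $D+1$ equal parts, the interior of one part misses any $D$ given numbers. We apply this to the moduli of the roots of $P^*$ in Lemma \ref{monic} and take the middle third of that part. This yields constants $1=\kappa_0\geq\kappa_1\geq\dots\geq\kappa_D>0$ such that, for every unit vector $P\in\PP_D$, every subinterval of $W_0$ of length $\lambda_{j-1}$ contains an interval $W$ of length $\lambda_j$ with $|P(w)|\geq2\kappa_j$ for $|w|\in W$.\\

Call an interval $W$ \textit{$j$-good for $Q$} if there is $P\in\PP_D$ with
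$$
\|P\|\leq1,\qquad|P(w)|\geq\kappa_j\ \text{ for }|w|\in W,\qquad\|H_QP\|\leq2^js_{j+1}(H_Q).
$$
Taking $P=1$ shows that $W_0$ is $0$-good for every $Q$. We construct intervals
$$
W_0=W_0(Q)\supset W_1(Q)\supset\dots\supset W_D(Q)
$$
such that $W_j(Q)$ has length $\lambda_j$ and is $j$-good for $Q$. To \textit{renew level $j$ at $Q$} means to let $P$ be the $(j+1)$-th right singular vector of $H_Q$ and to choose $W_j(Q)\subset W_{j-1}(Q)$ with $|P(w)|\geq2\kappa_j$ for $|w|\in W_j(Q)$.\\

At $Q_0$ we renew the levels $1,\dots,D$. For $Q\neq Q_0$, let $j(Q)$ be the least $j$ such that $W_j(\widehat Q)$ is not $j$-good for $Q$, with $j(Q):=D+1$ if there is none. We put $W_j(Q):=W_j(\widehat Q)$ for $j<j(Q)$ and renew the remaining levels. Let $I_Q:=W_D(Q)$, and let $P_Q$ be a polynomial showing that $W_{j(Q)-1}(Q)$ is good for $Q$. That interval contains both $I_Q$ and $I_{\widehat Q}$, so (i) holds. Moreover, $\|H_QP_Q\|\leq2^Ds_{j(Q)}(H_Q)$. It remains to prove that, for $1\leq j\leq D$,
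\begin{equation}\label{packing}
\sum_{Q:\,j(Q)=j}s_j(H_Q)\leq C\sum_{Q\ \mathrm{final}}\|H_Q\| .
\end{equation}

Suppose that $j(Q)=j$. Let $R$ be the smallest strict ancestor of $Q$ at which level $j$ was renewed, and let $P$ be the singular vector used there. Then $W_j(\widehat Q)=W_j(R)$ is not $j$-good for $Q$, although it lies in an interval which is $(j-1)$-good for $Q$. This forces $s_j(H_Q)>2s_{j+1}(H_Q)$.\\

Let $E$ be the projection onto the span of the first $j$ right singular vectors of $H_Q$. The polynomial $P-EP$ has norm at most $1$, and $\|H_Q(P-EP)\|\leq s_{j+1}(H_Q)$. It must therefore have modulus less than $\kappa_j$ at some point $w$ with $|w|\in W_j(R)$. Thus $|(EP)(w)|\geq\kappa_j$ and $\|EP\|\geq\kappa_j/\sqrt{D+1}$. If $\Lambda_R$ is the functional attached to $H_R$ by Lemma \ref{kyfan}, we conclude that
\begin{equation}\label{onegain}
s_j(H_Q)\leq C\bigl(N_j(H_Q)-\Lambda_R(H_Q)\bigr).
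\end{equation}

Now let $R$ be any non-final square at which level $j$ is renewed. Let $\mathcal C(R)$ consist of the maximal squares strictly inside $R$ which are final or at which level $j$ is renewed. These squares partition $R$, so by additivity
$$
\sum_{Q\in\mathcal C(R)}\bigl(N_j(H_Q)-\Lambda_R(H_Q)\bigr)=\sum_{Q\in\mathcal C(R)}N_j(H_Q)-N_j(H_R).
$$
Every term on the left is non-negative. When we sum over $R$, the right-hand sides telescope to at most $\sum_{Q\ \mathrm{final}}N_j(H_Q)$. Together with \eqref{onegain}, this proves \eqref{packing}.
\end{proof}

\section{The corona theorem}

\begin{theorem}\label{MainTheorem}
Let $\Gamma$ be a network, let $n\geq1$ and let $\delta>0$. There is a constant $C=C(\Gamma,n,\delta)$ with the following property. If $\Omega\subset\Sphere$ is an open set with $\partial\Omega\subset\Gamma$ and $f_1,\dots,f_n\in H^\infty(\Omega)$ satisfy \eqref{data}, then there are $g_1,\dots,g_n\in H^\infty(\Omega)$ such that $\sum_j f_jg_j=1$ and $\|g_j\|_\infty\leq C$ for each $j$.
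\end{theorem}

\begin{proof}
In this proof, constants depend only on $\Gamma$, $n$ and $\delta$. Write $F:=(f_1,\dots,f_n)$. Suppose that there is no solution bounded by $K$. We will show that $K\leq C$.\\

Take $\mu$ and $e_1,\dots,e_n$ from Lemma \ref{duality}, and consider the annihilators
$$
\sigma_l:=f_l\mu-e_l,\qquad\sigma_{lm}:=f_m\sigma_l-f_l\sigma_m=f_le_m-f_me_l\qquad(1\leq l,m\leq n).
$$
Then $\|\sigma_{lm}\|_1\leq2/K$. By \eqref{product}, their Cauchy transforms satisfy $h_{lm}=f_mh_l-f_lh_m$. Fix $\eta>0$ and take $K_1,K_2$ from Lemma \ref{boundary}.\\

\textit{Step 1: the grid.} Let $L$ be a large integer. For $v\in[2^{L-2},3\cdot2^{L-2}]^2$, put $Q_0:=v+[-2^L,0)^2$, a square which contains $\Gamma$. Consider its half-open dyadic subsquares down to side length $2^{-L}$. For almost every $v$, formula \eqref{flux} holds for all these squares and all the annihilators above. We fix such a $v$.\\

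For each of these squares $Q$, let $Q^\natural$ be the standard dyadic square of the same size which contains the lower left corner of $Q$. Then $\overline Q\subset3Q^\natural$. For $1\leq k\leq n$, let $\Pi_Q^k$ be the product of:
\begin{itemize}
\item the polynomials $\Pi_{Q^\natural}$ given by Theorem \ref{FiniteRank} for $f=f_k$ and for each of the $n+n^2$ annihilators $\sigma_l$, $\sigma_{lm}$;
\item the factors $w-f_k(x_1)$ and $w-f_k(x_2)$, where $x_\nu\in K_\nu\cap X_Q$; we use the factor $w$ if this set is empty.
\end{itemize}
This is a monic polynomial of degree $D:=(n+n^2)d_0+2$ with roots in $\overline\DD$. For $w\in\overline\DD^n$ write $\Theta_Q(w):=\sum_k|\Pi_Q^k(w_k)|$, and put
$$
\mathcal E(Q):=\sum_{l,m}\int_{\partial Q}|h_{lm}|\,\Theta_Q(F)\,|dz|,\qquad
\mathcal E'(Q):=\sum_l\int_{\partial Q}|h_l|\,\Theta_Q(F)\,|dz| .
$$

On $\overline\DD$, each $|\Pi_Q^k|$ is at most $2^D$ times the modulus of any one of its listed factors. In each integral we keep only the factor belonging to the Cauchy transform that appears there. This gives majorants which are measurable in $v$. For a non-negative function $u$, the integral of $\int_{\partial Q}u\,|dz|$ over all positions of the corner of $Q$ in $Q^\natural$ is at most $4\ell(Q)\int_{3Q^\natural}u\,dA$. So by Theorem \ref{FiniteRank}, the mean over $v$ of the majorant of $\sum_Q\mathcal E(Q)$ is at most $C/K$. The mean of the majorant of
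$$
\mathcal E':=\mathcal E'(Q_0)+\sum_{Q\ \mathrm{final}}\mathcal E'(Q)
$$
involves only the generations of side length $2^L$ and $2^{-L}$ in a convergent series, so it tends to $0$ as $L\to\infty$. We can therefore choose $L$ and $v$ such that
\begin{equation}\label{errors}
\sum_Q\mathcal E(Q)\leq\frac CK,\qquad\mathcal E'\leq\eta .
\end{equation}
On each $K_\nu$, the function $F$ is a uniformly continuous function of $\zeta$. Taking $L$ large, we may thus also assume that
\begin{equation}\label{fine}
\Theta_Q(F)\leq\eta\quad\text{on }(K_1\cup K_2)\cap X_Q,\text{ for every final }Q .
\end{equation}

\textit{Step 2: local solutions.} For each $k$, define an additive family on $\PP_D$ by
$$
H_Q^kP:=\Bigl(\int_{X_Q}P(f_k)F^\alpha\sigma_{lm}\Bigr)_{l,m,\alpha},\qquad\alpha\in\{0,\dots,D-1\}^n .
$$
We have $\sum_{Q\ \mathrm{final}}\|H_Q^k\|\leq C/K$. Since $\|\Pi_Q^k\|\geq1$, formula \eqref{flux} gives
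$$
s_{D+1}(H_Q^k)\leq\|H_Q^k\Pi_Q^k\|\leq C\mathcal E(Q).
$$
Apply Lemma \ref{walls} with $W_0=[\delta/4,\delta/2]$. We obtain intervals $I_Q^k$ and polynomials $P_Q^k$ with
\begin{equation}\label{cost}
\sum_{Q\neq Q_0}\|H_Q^kP_Q^k\|\leq\frac CK .
\end{equation}
Put $\rho:=\lambda/(10D+2)$. Choose a wall $\tau_Q^k\in I_Q^k$ at distance at least $\rho$ from the moduli of the roots of $\Pi_Q^k$ and of the corresponding polynomials for the children of $Q$. This is possible because there are at most $5D$ such numbers. For $w\in\CC^n$ let
$$
\phi_l^Q(w):=\frac{\mathbf 1_{\{|w_l|>\tau_Q^l\}}}{w_l}\prod_{k<l}\mathbf 1_{\{|w_k|\leq\tau_Q^k\}} .
$$
Then $\sum_lw_l\phi_l^Q(w)=1$ whenever $\max_k|w_k|\geq\delta$. Define $u_Q:=\sum_l\phi_l^Q(F)h_l$ on $\CC\setminus\Gamma$. The integral of a function over the boundary of a square is the sum of its integrals over the boundaries of the children. Hence
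\begin{equation}\label{telescope}
\sum_{Q\ \mathrm{final}}\int_{\partial Q}u_Q\,dz=\int_{\partial Q_0}u_{Q_0}\,dz+\sum_{Q\neq Q_0}\int_{\partial Q}(u_Q-u_{\widehat Q})\,dz .
\end{equation}

We will use the following consequence of Lemma \ref{hermite}. Suppose that $\beta(w)=\prod_k\beta_k(w_k)$, where each $\beta_k$ is bounded by $C$ and is holomorphic in the disks of radius $\rho$ about the roots of $\Pi_Q^k$. Then there is a polynomial $q$, of degree less than $D$ in each variable and with coefficients bounded by $C$, such that
\begin{equation}\label{interp}
|\beta-q|\leq C\Theta_Q\quad\text{on }\overline\DD^n .
\end{equation}

\textit{Step 3: the cost of moving the walls.} Let $Q\neq Q_0$. The Koszul identity reads
$$
u_Q-u_{\widehat Q}=\sum_{l\neq m}\phi_l^Q(F)\,\phi_m^{\widehat Q}(F)\,h_{lm} .
$$
Fix $l\neq m$ and put $i:=\min(l,m)$. The function $\phi_l^Q\phi_m^{\widehat Q}$ is a product $\prod_k\beta_k(w_k)$ as above, because both walls $\tau_Q^k$ and $\tau_{\widehat Q}^k$ avoid the roots of $\Pi_Q^k$. The factor $\beta_i$ vanishes unless $|w_i|$ lies between $\tau_Q^i$ and $\tau_{\widehat Q}^i$, and there $|P_Q^i|\geq c$. On each disk of radius $\rho$ about a root, $\beta_i$ vanishes either identically or nowhere. We can therefore write $\beta_i=P_Q^i\widetilde\beta_i$, where $\widetilde\beta_i$ is again bounded and holomorphic in these disks. By \eqref{interp},
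$$
\bigl|\phi_l^Q(w)\phi_m^{\widehat Q}(w)-P_Q^i(w_i)q(w)\bigr|\leq C\Theta_Q(w)
$$
for a polynomial $q$ as described there. By \eqref{flux}, the integral of $P_Q^i(f_i)q(F)h_{lm}$ over $\partial Q$ is a combination of the coordinates of $H_Q^iP_Q^i$ with bounded coefficients. Summing, and using \eqref{errors} and \eqref{cost}, we get
\begin{equation}\label{switch}
\sum_{Q\neq Q_0}\Bigl|\int_{\partial Q}(u_Q-u_{\widehat Q})\,dz\Bigr|\leq C\sum_{Q\neq Q_0}\Bigl(\sum_i\|H_Q^iP_Q^i\|+\mathcal E(Q)\Bigr)\leq\frac CK .
\end{equation}

\textit{Step 4: the first and last generations.} Let $Q$ be either $Q_0$ or a final square. Apply \eqref{interp} to each $\phi_l^Q$ to get polynomials $q_l$. By \eqref{flux},
$$
\Bigl|\int_{\partial Q}u_Q\,dz-\sum_l\int_{X_Q}q_l(F)\sigma_l\Bigr|\leq C\mathcal E'(Q).
$$
If $Q=Q_0$, then $X_Q=X$, and the integrals over $X_Q$ vanish because each $\sigma_l$ is an annihilator. If $Q$ is final, we write
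$$
\sum_lq_l(F)\sigma_l=\mu+\Bigl(\sum_lf_lq_l(F)-1\Bigr)\mu-\sum_lq_l(F)e_l .
$$
The boundary functions satisfy \eqref{data} almost everywhere, so the bracket is at most $C\Theta_Q(F)$ in modulus. By \eqref{fine} it is at most $C\eta$ on $K_1\cup K_2$, and it is at most $C$ elsewhere. The sets $X_Q$ for final $Q$ partition $X$, and $\int_X\mu=1$. Therefore
$$
\Bigl|\int_{\partial Q_0}u_{Q_0}\,dz\Bigr|+\Bigl|\sum_{Q\ \mathrm{final}}\int_{\partial Q}u_Q\,dz-1\Bigr|\leq\frac CK+C\eta(1+\|\mu\|_1).
$$
Combining this with \eqref{telescope} and \eqref{switch} gives
$$
1\leq\frac CK+C\eta(1+\|\mu\|_1).
$$
Neither $C$ nor $\mu$ depends on $\eta$. Letting $\eta\to0$, we obtain $K\leq C$.
\end{proof}

\begin{remark}
The corona problem is invariant under M\"obius transformations, so Theorem \ref{MainTheorem} also covers finite unions of $C^1$ arcs on the sphere which pass through infinity. The shape of $\Gamma$ enters the estimates only through the constants of Lemma \ref{geometry}. Part (ii) of that lemma can fail for a Lipschitz graph which zigzags steeply at infinitely many scales, and this is where the method stops.
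\end{remark}

\begin{thebibliography}{99}

\bibitem{ALL} N. L. Alling, \textit{A proof of the corona conjecture for finite open Riemann surfaces}, Bull. Amer. Math. Soc. \textbf{70} (1964), 110--112.

\bibitem{BEH} M. Behrens, \textit{The corona conjecture for a class of infinitely connected domains}, Bull. Amer. Math. Soc. \textbf{76} (1970), 387--391.

\bibitem{BHA} R. Bhatia, \textit{Matrix analysis}, Springer, New York, 1997.

\bibitem{CAR} L. Carleson, \textit{Interpolations by bounded analytic functions and the corona problem}, Ann. of Math. (2) \textbf{76} (1962), 547--559.

\bibitem{CAR2} L. Carleson, \textit{On $H^\infty$ in multiply connected domains}, Conference on harmonic analysis in honor of Antoni Zygmund, Wadsworth, 1983, 349--372.

\bibitem{EG} J. M. Enr\'iquez-Salamanca and M. J. Gonz\'alez, \textit{A new approach to the corona theorem for domains bounded by a $C^{1+\alpha}$ curve}, Ann. Acad. Sci. Fenn. Math. \textbf{40} (2015), 767--772.

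\bibitem{EG2} J. M. Enr\'iquez-Salamanca and M. J. Gonz\'alez, \textit{On the corona theorem on smooth curves}, arXiv:1811.04434.

\bibitem{FBY} M. Fortier Bourque and M. Younsi, \textit{Finitely connected domains, rational maps and Ahlfors functions}, arXiv:1309.2885.

\bibitem{GAM} T. W. Gamelin, \textit{Localization of the corona problem}, Pacific J. Math. \textbf{34} (1970), 73--81.

\bibitem{GAR} J. B. Garnett, \textit{Bounded analytic functions}, revised first edition, Springer, New York, 2007.

\bibitem{GJ} J. B. Garnett and P. W. Jones, \textit{The corona theorem for Denjoy domains}, Acta Math. \textbf{155} (1985), 27--40.

\bibitem{HAN} J. Handy, \textit{The corona theorem on the complement of certain square Cantor sets}, arXiv:0712.1039.

\bibitem{JM} P. W. Jones and D. E. Marshall, \textit{Critical points of Green's function, harmonic measure, and the corona problem}, Ark. Mat. \textbf{23} (1985), 281--314.

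\bibitem{MOO} C. N. Moore, \textit{The corona theorem for domains whose boundary lies in a smooth curve}, Proc. Amer. Math. Soc. \textbf{100} (1987), 266--270.

\bibitem{TRI} R. L. Moore, \textit{Concerning triods in the plane and the junction points of plane continua}, Proc. Nat. Acad. Sci. U.S.A. \textbf{14} (1928), 85--88.

\bibitem{NTV} F. Nazarov, S. Treil and A. Volberg, \textit{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. \textbf{190} (2003), 151--239.

\bibitem{NEW} B. M. NewDelman, \textit{Homogeneous subsets of a Lipschitz graph and the corona theorem}, Publ. Mat. \textbf{55} (2011), 93--121.

\bibitem{SAR} A. D. Sarkar, \textit{Subadditivity of analytic capacity}, arXiv:2612.12389.

\end{thebibliography}

\end{document}
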